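\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{propA}{Proposition A}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\pa}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\DIV}{\operatorname{Div}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\grad}{\operatorname{grad}}

\title{Finite-time collapse of handles in relaxational fluid vesicle dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Canham-Helfrich energy, Stokes system, fluid vesicle, finite-time singularity, change of topology, Clifford torus}

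\begin{document}
\begin{abstract}
A smooth fluid vesicle relaxing in a Stokes fluid can become singular in finite time and lose a handle. Such a collapsing handle can be attached at any non-umbilic point of any vesicle, with no symmetry assumption. It shrinks linearly in time, at a speed that we determine, and its asymptotic shape is the inverted Clifford torus.
\end{abstract}
\maketitle

\section*{Introduction}
In \cite{L1} Lengeler began the analysis of the following model for a viscous, inextensible membrane in a viscous fluid. A closed embedded surface $\Gamma_t$ in a smooth bounded domain $\Omega\subset\R^3$ moves with normal velocity $w=u\cdot\nu$, where $u$ is continuous and
\begin{equation}\label{sys}
\begin{aligned}
\Div S&=0,&\Div u&=0&&\text{in }\Omega\setminus\Gamma_t,\\
\DIV T+[\![S]\!]\nu&=(\grad_{L_2}F)\,\nu,&\DIV u&=0&&\text{on }\Gamma_t,\\
&&u&=0&&\text{on }\pa\Omega.
\end{aligned}
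\end{equation}
The bulk and surface stresses are $S=2\mu_bDu-\varpi I$ and $T=2\mu\D u-qP$, with viscosities $\mu_b,\mu>0$ and pressures $\varpi,q$. We write $\nu$ for the outer normal, $[\![S]\!]$ for the outer minus the inner trace, $P$ for the tangential projection, $\DIV$ for the surface divergence, and $Du$ and $\D u=P(Du)P$ for the rates of strain. If $k=-\nabla\nu$ is the second fundamental form, $H$ its trace and $K$ its determinant, the Canham-Helfrich energy and its gradient are
\[F=\frac\kappa2\int_\Gamma(H-C_0)^2,\qquad \grad_{L_2}F=\kappa\big(\Delta H+H(\tfrac12H^2-2K)+2C_0K-\tfrac12C_0^2H\big).\]
For test fields $\phi$ vanishing on $\pa\Omega$, the force balance reads
\begin{equation}\label{weak}
\int_\Omega S:\nabla\phi+\int_\Gamma T:\D\phi=-dF(\phi\cdot\nu).
\end{equation}
Area and enclosed volume are conserved, and $\frac{d}{dt}F=1-M^2$, where
\[M^2:=1+2\mu_b\int_\Omega|Du|^2+2\mu\int_\Gamma|\D u|^2.\]
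The velocity $u$, and hence $M$, is determined by the current surface.

K\"ohne and Lengeler \cite{KL} proved that \eqref{sys} is locally well-posed. Lengeler \cite{L2} then showed that solutions starting near a local minimizer of $F$ exist globally and converge. This leaves the question whether all solutions exist globally. The introduction of \cite{L1} names concentration of energy and self-contact as the possible obstructions. We know of no earlier proof that either occurs.

We show that energy does concentrate in finite time, and we describe the singularity. Take any smooth vesicle and a point on it with principal curvatures $k_1\ne k_2$. Theorem \ref{main} states that one can attach there an arbitrarily small handle whose size $r(t)$ tends to zero at a finite time $t_*$, with
\[r(t)\sim\gamma\,\frac{\kappa\,d_*}{\mu}\,(t_*-t),\qquad d_*\approx|k_1-k_2|.\]
Here $\gamma>0$ is a universal constant. The curvature blows up like $(t_*-t)^{-1}$, the rescaled handle converges to the inverted Clifford torus, and the vesicle converges to an embedded surface whose genus is smaller by one. Thus global regularity fails in every positive genus, in every container and for all material parameters. For $C_0=0$ it fails for tori with energy arbitrarily close to the absolute minimum $4\pi^2\kappa$ from \cite{MN}. The stability theorem of \cite{L2} therefore has no version in which closeness to a minimizer is replaced by a uniform smallness condition on the excess energy. Our construction tunes one angle, and the singularity persists under perturbations of the resulting one-parameter family. Vesicles of genus zero are not covered.

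There are related results for other evolutions. Blatt \cite{Bl} found Willmore flows that become singular in finite or infinite time, and \cite{DMRS} analyzes a loss of topology for Willmore flows of tori of revolution. Flows with penalized area and volume can shrink to a point \cite{MW}. Wheeler \cite{Wh} constructed finite-time pinch-off for surface diffusion. A free boundary with fluid on only one side can touch itself while its curvature stays bounded; see \cite{GG}.

The force behind the collapse is the one that Bauer and Kuwert \cite{BK} exploited for connected sums. A handle of size $r$ interacts with the trace-free curvature of the surface that carries it. In our normalization the interaction energy is $4\pi\kappa\,r|k_1-k_2|\cos2\vartheta$, where $\vartheta$ is the orientation of the handle. (Energy expansions for degenerating Clifford tori also appear in \cite{IMM}.) Shrinking the handle dissipates energy at a rate proportional to $\mu\dot r^2$, independently of $r$. One therefore expects $\dot r\approx-c\cos2\vartheta$ and $r\dot\vartheta\approx c'\sin2\vartheta$. A similar rotational instability was described for harmonic map bubbles in \cite{BW}.

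To justify these equations we combine modulation with a higher energy estimate, as in \cite{RS}, and with a shooting argument, as in \cite{MZ}. Our higher energy is the dissipation itself. The main difficulty is that the bulk and the surface viscosity scale differently. The dissipation bounds the velocity of the handle only by $r^{-1/2}M$, while we must compute it up to $o(1)$. We do this by a reciprocity identity with the Stokes flows on the limiting handle.

Section \ref{handle} contains the linear theory on the inverted Clifford torus. Section \ref{static} treats a single vesicle with a small handle, and section \ref{velocity} its velocity and dissipation. The main theorem is stated and proved in section \ref{collapse}. The appendix provides higher regularity.

We close with some notation. Surfaces are connected, $B_s=B_s(0)$, and tangential tensors are regarded as $3\times3$ matrices. We write $F'$ and $F''$ for derivatives with respect to the parametrization, so that $F'(\phi)=dF(\phi\cdot\nu)$. In all proofs we rescale time so that $\kappa=1$. We fix
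\[\epsilon=1/1000,\qquad\sigma=1/20.\]
For a handle with centre $p$ and size $r$ let $\rho=(r^2+|x-p|^2)^{1/2}$. A \emph{cell} is the intersection $U$ of the surface with a ball of radius $c\rho(x)$ about one of its points $x$, where $c>0$ is small and fixed. We denote by $|f|_m$ and $|f|_*$ the norms of $f$ in $H^m$ and $W^2_4$ after $U$ has been dilated to unit size. Thus, for $m\ge0$,
\[|f|_m=\sum_{j\le m}\rho^{j-1}\|\nabla^jf\|_{L_2(U)}.\]
Estimates of these quantities are meant for every cell, and right hand sides may refer to slightly larger cells. The sum $\sum_U$ runs over a cover with boundedly many cells for each dyadic range of $\rho$.

\section{The inverted Clifford torus}\label{handle}
In this section $p=0$ and $r=1$. Projecting the Clifford torus in $S^3$ stereographically from one of its points gives
\[(s_1,s_2)\mapsto\frac{(\sqrt2\sin s_1,\ \sqrt2\sin s_2,\ \cos s_2-\cos s_1)}{2-\cos s_1-\cos s_2}.\]
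The image is the cubic surface
\[\CC=\{x_3(|x|^2-1)=x_1^2-x_2^2\}.\]
It is critical for $W=\frac12\int H^2$, and $W(\CC)=4\pi^2-8\pi$. In polar coordinates $(\varrho,\theta)$ for $x'=(x_1,x_2)$, its end is the graph $x_3=\cos2\theta+O(\varrho^{-2})$, with corresponding bounds for all derivatives. In particular $k=O(\rho^{-2})$. We orient $\CC$ so that $\nu\to e_3$ at infinity. It is invariant under the reflections in $x_1$ and in $x_2$, hence under the half-turn about $e_3$. It is also invariant under $\iota(x)=(x_2,x_1,-x_3)$, which exchanges its two sides.

A punctured torus has only finitely many conformal automorphisms. Hence
\begin{equation}\label{rigid}
\text{every complete conformal vector field on $\CC$ vanishes.}
\end{equation}
This applies to Killing fields and to conformal fields of linear growth. Consequently the functions $\xi\cdot\nu$, with $\xi$ an infinitesimal similarity of $\R^3$, form a space $\mathcal Z$ of dimension seven. It is spanned by three translations, two tilts (rotations about horizontal axes), and
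\[Z_1=x\cdot\nu=\cos2\theta+O(\rho^{-2}),\qquad Z_2=(e_3\times x)\cdot\nu=2\sin2\theta+O(\rho^{-2}).\]
Note that $Z_1$ is even under the reflections and odd under $\iota$, while $Z_2$ is odd under the reflections. Let $\Pi$ be the projection onto $\mathcal Z$ that is orthogonal in $L_2(\CC\cap B_{10})$.

Let $Q(f)=\int fLf$ be the second variation of $W$ at $\CC$. By the appendix of \cite{L2},
\[Lf=\Delta^2f+\Div(a_1\nabla f)+a_0f,\qquad a_1=O(\rho^{-4}),\quad a_0=O(\rho^{-6}),\]
and $L\mathcal Z=0$ by invariance. Let $\HH$ and $\mathcal V$ be the spaces of functions and of tangent fields, respectively, with finite norms
\[\|f\|_\HH^2=\|\nabla^2f\|_{L_2}^2+\|f\|^2_{L_2(\CC\cap B_{10})},\qquad\|v\|_{\mathcal V}^2=\|\nabla v\|^2_{L_2}+\|v\|^2_{L_2(\CC\cap B_{10})}.\]
Poincar\'e's inequality on consecutive dyadic annuli gives
\begin{equation}\label{growth}
|f|_2\le C\rho(1+\log\rho)^{1/2}\|f\|_\HH,\qquad|v|_1\le C(1+\log\rho)^{1/2}\|v\|_{\mathcal V}.
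\end{equation}
Compactly supported elements are dense in both spaces, by the logarithmic Hardy inequality and cutoffs depending on $(\log\rho)/n$. Moreover $\mathcal Z\subset\HH$.

\begin{lemma}\label{jacobi}
\begin{itemize}
\item[(i)] If $Lf=0$ and $f=O(\rho^{2-\epsilon})$, then $f\in\mathcal Z$.
\item[(ii)] We have $Q(f)\ge c\|f-\Pi f\|_\HH^2$ for all $f\in\HH$.
\item[(iii)] For compactly supported $f$ with $\Pi f=0$ and compactly supported tangent fields $v$,
\[\sup\rho^{\epsilon-2}|f|_3\le C\sup\rho^{2+\epsilon}|Lf|_{-1},\qquad\sup\rho^{-3/4}|v|_1\le C\sup\rho^{1/4}|\D v|_0.\]
\end{itemize}
\end{lemma}
\begin{proof}
By Weiner \cite{We}, the second variation of the Willmore energy at the Clifford torus is given by $\tilde L=(\tilde\Delta+2)(\tilde\Delta+4)$, where $\tilde\Delta=2(\pa_{s_1}^2+\pa_{s_2}^2)$. This operator is nonnegative. Its kernel has dimension eight and contains $\cos s_1$, $\sin s_1$ and $\sin s_2$. By conformal invariance, $Q(f)=\int\tilde f\tilde L\tilde f$ for compactly supported $f$, where $\tilde f=2\rho^{-2}f$.

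(i) The function $\tilde f$ tends to zero at the puncture, and $\tilde L\tilde f$ is supported there. Cutting off shows that $\tilde L\tilde f$ annihilates all test functions vanishing to second order at the puncture. It also annihilates the three functions above, whose $1$-jets there are independent. Hence $\tilde L\tilde f=0$. The elements of $\ker\tilde L$ vanishing at the puncture form a space of dimension seven, which must therefore correspond to $\mathcal Z$.

(ii) By \eqref{growth}, Bochner's formula and the decay of the coefficients, $Q-\|\cdot\|_\HH^2$ is weakly continuous on $\HH$. By density, $Q\ge0$. A null vector solves $Lf=0$ and so lies in $\mathcal Z$ by (i). Coercivity on $\ker\Pi$ follows.

(iii) We use the blow-up argument that is standard in gluing constructions. Suppose that the left hand side equals $1$ along a sequence while the right hand side tends to $0$. By the interior elliptic estimate, or by Korn's inequality, the weighted norm $|\cdot|_0$ is bounded below on some cells $U_n$. If these cells remain bounded, a nonzero limit on $\CC$ contradicts (i) or \eqref{rigid}. Otherwise we rescale $U_n$ to unit size. On $\R^2\setminus\{0\}$ we obtain a nonzero biharmonic function bounded by $C\varrho^{2-\epsilon}$, or a nonzero Killing field bounded by $C\varrho^{3/4}$. Neither exists, since the exponents are not integers.
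\end{proof}

Next we construct the membrane flows that accompany a dilation and a rotation of the handle.

\begin{lemma}\label{stokes}
For $j=1,2$ there are unique $v_j\in\mathcal V$ and $q_j\in L_2(\CC)$ such that $\phi_j=v_j+Z_j\nu$ and $T_j=2\D\phi_j-q_jP$ satisfy $\DIV\phi_j=0$ and $P\DIV T_j=0$. They obey
\[|v_j|+\rho|\nabla v_j|+\rho|T_j|\le C\rho^{\epsilon-1},\]
with corresponding bounds for higher derivatives. There are constants $m_j>0$ such that
\begin{equation}\label{gram}
-\int_\CC(T_j:k)Z_i=m_j\delta_{ij},\qquad\int_\CC(T_j:k)Z=0\quad\text{for translations and tilts }Z.
\end{equation}
The homogeneous problem, with $0$ in place of $Z_j$, has only the trivial solution with $|v|_1\le C\rho^{3/4}$ and $\D v,q\in L_2$.
\end{lemma}
\begin{proof}
The identity $2\int|\D v|^2=\int|\nabla v|^2+(\Div v)^2-K|v|^2$, compactness and \eqref{rigid} give $\|v\|_{\mathcal V}\le C\|\D v\|_{L_2}$. The map $\Div:\mathcal V\to L_2$ is onto. Indeed, we solve the planar equation on the end and cut off, remove the integral of the compactly supported error with the field $x'/\varrho^2$, and remove the rest with Bogovskii's operator. This gives existence and uniqueness.

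On the end, $(v_j,q_j)$ solves the planar Stokes system with a prescribed divergence and a force in divergence form. By \eqref{growth} and interior estimates, both data are $O(\rho^{-2}\log\rho)$. The Calder\'on-Zygmund estimate gives $\nabla v_j,q_j\in L_s$ for all $s>1$. Interior estimates then give the asserted decay, with $v_j$ replaced by $v_j-v_j(\infty)$. The half-turn symmetry forces $v_j(\infty)=0$.

Since $\D\phi_i=\D v_i-Z_ik$, integration by parts gives $-\int(T_j:k)Z_i=2\int\D\phi_i:\D\phi_j$. For $i\neq j$ this vanishes by reflection. If $\D\phi_1=0$, then $\phi_1-x$ is a nonzero tangent conformal field of linear growth, contrary to \eqref{rigid}. The same argument applies to $\phi_2-e_3\times x$. Hence $m_j>0$. Furthermore $\int(T_j:k)\nu=\int\DIV T_j=0$. Tilts are odd under the half-turn, while $T_j:k$ is even.

For the last claim, Korn's inequality on an exterior planar domain shows that $\nabla v$ is square integrable up to a constant skew matrix. The growth bound makes this matrix zero, so $v\in\mathcal V$.
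\end{proof}

\section{Vesicles with a small handle}\label{static}
Fix a smooth closed surface $\Gamma^*\subset\Omega$ and a non-umbilic point on it. We choose coordinates in which this point is $0$, $\nu(0)=e_3$, and $k(0)=\operatorname{diag}(k_1,k_2)$ with $d:=k_2-k_1>0$. Put $K_0=\|k\|_{L_4(\Gamma^*)}+1$.

A handle is a surface $\CC'=p+rO\CC$ with $O\in SO(3)$. We write $O=O'R_\vartheta$, where $R_\vartheta$ is the rotation by $\vartheta$ about $e_3$ and $O'$ is the shortest rotation from $e_3$ to $Oe_3$. We carry $\Pi$, $Z_j$ and $\phi_j$ to $\CC'$ without change of size, and $T_j$ with a factor $1/r$. The norm of $\HH$ is scaled so that its leading part remains $\|\nabla^2f\|_{L_2}$. The symbols $L,Q,k',K'$ now refer to $\CC'$.

Let $0<\delta'\ll\delta\ll1$ be constants depending on $\Gamma^*$. A smooth closed surface $\Gamma\subset\Omega$ is \emph{admissible}, with parameters $(p,O,r)$, if the following conditions hold.
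\begin{itemize}
\item[(A1)] $\Gamma$ consists of the normal graph of a function $f$ over $\CC'\cap B_{5\delta}$ and the normal graph of a function $f^*$ over $\Gamma^*\setminus B_\delta$, which agree on their overlap, and $\Pi f=0$.
\item[(A2)] $|f|_*\le\rho^{5/4}$, $\ \|k\|_{L_4(\Gamma\setminus B_{\delta/2})}\le K_0$, and $|p|+|Oe_3-e_3|+\|f^*\|_{C^1}\le\delta'$.
\item[(A3)] $M\le r^{-2\epsilon}$.
\end{itemize}
From now on $r$ is sufficiently small. Constants do not depend on $r$ or $\Gamma$, but they may depend on $\delta$ unless we say otherwise. We identify fields on $\Gamma$ and on $\CC'$ through the graph map.

Let $N$ be a transversal field that equals the normal of $\CC'$ at the nearest point in $B_{4\delta}$, equals that of $\Gamma^*$ outside $B_{5\delta}$, and is interpolated in between. A field $\phi$ on $\Gamma$ is extended to a field $\Ext\phi$ on $\Omega$ by continuing it constantly along $N$ and cutting off at distance $c\rho$. Then
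\begin{equation}\label{ext}
|\nabla\Ext\phi|\le C(|\nabla\phi|+|\phi|/\rho),\qquad\|\nabla\Ext\phi\|_{L_2(\Omega)}^2\le C\sum_U\rho|\phi|_1^2.
\end{equation}

We shall use two Taylor expansions. On a cell dilated to unit size, the integrand of $F$ is smooth in $(f,\nabla f)$ and a quadratic polynomial in $\nabla^2f$, and $C_0$ is replaced by $\rho C_0$. Write $F'(\varphi N)=\int_{\CC'}\G(f)\varphi$ for variations of the graph. Since $H^3\subset W^2_4\subset C^1$, we obtain, with constants independent of $\delta$,
\begin{gather}
\G(f)=Lf+2C_0K'+\mathcal R,\qquad\rho^4|\mathcal R|_{-1}\le C(\rho^{-1}|f|_*+\rho)|f|_3+C\rho^3,\label{first}\\
|F''(\varphi N,\varphi N)-Q(\varphi)|\le C\sum_U(\rho^{-1}|f|_*+\rho)\,\rho^{-2}|\varphi|_2^2.\label{second}
\end{gather}

\begin{lemma}\label{basic}
Assume (A1) and (A2), and normalize $\int_\Omega\varpi=0$. Then
\begin{gather}
\|u\|_{H^1(\Omega)}+\|u\|_{L_4(\Gamma)}+\|S\|_{L_2(\Omega)}+\|T\|_{L_2(\Gamma)}\le CM,\qquad|u|_0\le C\rho^{-1/2}M,\label{stress}\\
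|dF(z)|^2\le CM^2\sum_U(r/\rho+\rho^{1/4})^2|z|_1^2\quad\text{for all functions $z$ on }\Gamma.\label{slope}
\end{gather}
Moreover $\|k\|_{H^1(\Gamma\setminus B_{2\delta})}\le CM$. If (A3) holds as well, then
\begin{equation}\label{close}
|f|_3\le C\ee\rho\quad\text{in }B_{4\delta},\qquad\text{where }\ee:=r^{-2\epsilon}\rho^{1-\epsilon}.
\end{equation}
\end{lemma}
\begin{proof}
Korn's inequality bounds $u$ in $H^1_0(\Omega)$. The area of $\Gamma$ in any ball of radius $s$ is at most $Cs^2$, so the trace $H^1_0(\Omega)\to L_4(\Gamma)$ is uniformly bounded.

The surface $\Gamma$ and each component of $\Omega\setminus\Gamma$ is a chain of overlapping connected pieces, one for each dyadic range of $\rho$, which are uniformly Lipschitz after rescaling. Given $z$ with mean zero, we pass its excess mass outward from each piece to the next and apply Bogovskii's operator on each piece. By the discrete Hardy inequality, this solves $\Div\phi=z$ with $\|\nabla\phi\|_{L_2}+\|\phi/\rho\|_{L_2}\le C\|z\|_{L_2}$. In the bulk $\phi$ has zero boundary values, and on $\Gamma$ it is tangent. Using these fields in \eqref{weak}, together with \eqref{ext}, bounds first $\varpi$ and then $q$ in $L_2$, up to additive constants.

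Two constants remain, the mean of $q$ and the jump in the mean of $\varpi$. By Alexandrov's theorem $H$ is not constant on $\Gamma^*\setminus B_{6\delta}$ if $\delta$ is small. So there are two fixed smooth fields supported outside $B_{6\delta}$ for which the pairs $(\int\phi\cdot\nu,\int\DIV\phi)$ are independent on $\Gamma^*$. They remain uniformly independent on $\Gamma$ if $\delta'$ is small. For these fields $|F'(\phi)|\le C$ by (A2). Now \eqref{weak} bounds both constants, which proves \eqref{stress}.

To obtain \eqref{slope} we test with $\Ext(z\nu)$. Here $\D(z\nu)=-zk$, and $\|zk\|_{L_2(U)}\le C(r/\rho+\rho^{1/4})|z|_1$ by (A2).

Outside $B_\delta$, the term $|k|^3$ is bounded in $L_{4/3}\subset H^{-1}$. So \eqref{slope} bounds $\Delta H$ in $H^{-1}$, and hence $H$ in $H^1$, by $CM$. The Codazzi equations give the bound for $k$. In the inner chart, \eqref{first} and \eqref{slope} give
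\[\rho^4|Lf|_{-1}\le CM\rho^2+C'\delta^{1/4}|f|_3,\]
with $C'$ independent of $\delta$. We cut $f$ off between $\pa B_{4\delta}$ and $\pa B_{5\delta}$, where $|f|_3\le CM$ is already known, and apply Lemma \ref{jacobi} (iii). For small $\delta$ the last term is absorbed, and $|f|_3\le CM\rho^{2-\epsilon}$ follows.
\end{proof}

We measure the force on the handle at the intermediate scale
\[\lambda:=r^{1/3}.\]
Fix a radial function $g$ on $\R^2$, smooth away from $0$, that equals $\varrho^2\log\varrho$ for $\varrho\le1/4$ and vanishes for $\varrho\ge1/2$. Then $\chi:=\frac12(g''-g'/\varrho)$ equals $1$ near $0$, and
\[(\pa_1^2-\pa_2^2)g=2\chi\cos2\theta,\qquad\pa_1\pa_2g=\chi\sin2\theta.\]
Away from the origin $\Delta^2g=-8\pi\zeta$, where $\zeta$ is supported in an annulus and $\int\zeta=1$.

Let $(x',x_3)$ now be coordinates in the frame $(p,O')$. We write $\chi$ for the function $\chi(|x'|/\lambda)$ on $\CC'$. Where $|x'|$ is comparable to $\lambda$, the surface $\Gamma$ is a graph $x_3=h(x')$. We define its averaged trace-free curvature by
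\[\alpha:=\int\lambda^{-2}\zeta(x'/\lambda)\,(\pa_2^2h-\pa_1^2h-2i\,\pa_1\pa_2h)\,dx'\in\mathbb C.\]

\begin{lemma}\label{force}
For admissible $\Gamma$,
\begin{align*}
F'(\chi Z_1N)&=4\pi\operatorname{Re}(e^{-2i\vartheta}\alpha)+O(r^{1/4}),\\
F'(\chi Z_2N)&=8\pi\operatorname{Im}(e^{-2i\vartheta}\alpha)+O(r^{1/4}).
\end{align*}
If $\lambda$ is varied while $\Gamma$ is kept fixed, then $|\lambda\pa_\lambda\alpha|\le Cr^{1/13}$ at $\lambda=r^{1/3}$.
\end{lemma}
\begin{proof}
By symmetry $\int K'\chi Z_j=0$. By \eqref{first} and \eqref{close}, the contribution of $\mathcal R$ is at most $C\sum_{\rho\le\lambda}\ee^2/\rho\le Cr^{1/4}$. This leaves $\int fL(\chi Z_j)$. Since $LZ_j=0$, the integrand is supported in the annulus $\lambda/4\le|x'|\le\lambda/2$.

On this annulus $f=h+O(r)$. The operator $L$ and the functions $Z_1,Z_2$ agree with $\Delta^2$, $\cos2(\theta-\vartheta)$ and $2\sin2(\theta-\vartheta)$ up to relative errors $O(r^2/\lambda^2)$. These replacements change the integral by $O(r/\lambda^2)=O(r^{1/3})$. By the identities for $g$, integration over the annulus gives
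\[\int h\,\Delta^2\big(\chi e^{2i(\theta-\vartheta)}\big)\,dx'=4\pi e^{-2i\vartheta}\alpha.\]
This proves the two formulas.

The same computation with $\lambda\pa_\lambda\chi$ in place of $\chi$ produces $\lambda\pa_\lambda\alpha$ in place of $\alpha$. That cutoff is supported in the annulus, so by \eqref{slope} the left hand sides are now $O(M\lambda^{1/4})=O(r^{1/13})$.
\end{proof}

The reciprocity identity mentioned in the introduction is the following.

\begin{lemma}\label{recip}
Assume (A1), (A2) and \eqref{close}, and let $\hat w=w/(N\cdot\nu)$. Then
\[\int_\Gamma\chi\,T_j:\D u=-\int_{\CC'}\chi\,(T_j:k')\,\hat w+O(r^{1/4}M).\]
\end{lemma}
\begin{proof}
Let $X=\mathrm{id}+fN$ be the graph map. We have $\|T_j\|_{L_2}\le C$, and $\ee\le r^{1/4}$ on the support of $\chi$. So, up to the stated error, the left hand side equals $\int_{\CC'}\chi T_j^{ab}\,\pa_aX\cdot\pa_bu$.

We integrate by parts, using $P\DIV T_j=0$ and $\nabla^2X=k'N+\nabla^2(fN)$. The main term is $-\int\chi(T_j:k')\,u\cdot N$, and $u\cdot N=\hat w+O(\ee|u|)$. Since $|T_j|\le C\rho^{-1}(r/\rho)^{1-\epsilon}$, the bound for $|u|_0$ in \eqref{stress} shows that all other terms are at most
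\[CM\sum_{\rho\le\lambda}(r/\rho)^{1-\epsilon}\ee\rho^{-1/2}+CM(r/\lambda)^{1-\epsilon}\lambda^{-1/2}\le Cr^{1/2-3\epsilon}M.\qedhere\]
\end{proof}

\section{Velocity and dissipation}\label{velocity}
On an admissible surface we decompose
\[u=a+\varphi N+v,\]
where $v$ is tangent to $\Gamma$ and $a\in\R^3$ is chosen so that $\Pi\varphi$ has no translation part. This determines $a$, because $\hat w=\varphi+a\cdot N+O(\ee|a|)$. Thus
\[\Pi\varphi=Z+Z_\omega,\qquad Z=b_1Z_1+b_2Z_2,\qquad Z_\omega=(\omega\times(x-p))\cdot N,\quad\omega\perp Oe_3,\]
and \eqref{stress} gives
\begin{equation}\label{crude}
|a|+|b|+r|\omega|\le Cr^{-1/2}M.
\end{equation}
Choose smooth cutoffs with $\chi_0^2+\chi_1^2=1$, where $\chi_0=1$ in $B_{2\delta}$ and $\chi_0=0$ outside $B_{3\delta}$. Let $\psi=\chi_0\varphi-\Pi\varphi$, regarded as a function on all of $\CC'$, and put
\begin{gather*}
Y^2=\|\psi\|_\HH^2+\|\chi_1\varphi\|_{H^2(\Gamma)}^2+\delta^{-2}|b|^2,\qquad y=r^{1/2}Y,\\
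\E=r^\sigma(1+y),\qquad\B=1+\E,\qquad\ell(s)=(1+\log_+(\delta/s))^{1/2}.
\end{gather*}
The quantity $\E$ will bound all errors in the equations of motion.

\begin{lemma}\label{modul}
For admissible $\Gamma$ we have
\begin{gather}
|\omega|\le C\ell(r)Y,\qquad|\varphi-\chi_0Z|_2\le C\rho\,\ell(\rho)Y,\label{phi}\\
b_1=-\frac{4\pi}{\mu m_1}\operatorname{Re}(e^{-2i\vartheta}\alpha)+O(\E),\qquad b_2=-\frac{8\pi}{\mu m_2}\operatorname{Im}(e^{-2i\vartheta}\alpha)+O(\E),\label{b}\\
F''(\varphi N,\varphi N)\ge cY^2-Cr^{-1-3\epsilon}|b|^2-C(M^2+|a|^2).\label{coerc}
\end{gather}
\end{lemma}
\begin{proof}
Let $z=\chi_0\varphi-Z=Z_\omega+\psi$. Near $\pa B_{4\delta}$ we have $z=-Z$, so $|\nabla z|\le CY$ there. Together with \eqref{growth} for $\psi$, this gives the bound for $\omega$. Hence $\|\nabla^2Z_\omega\|_{L_2(U)}\le C|\omega|r/\rho\le C(r/\rho)^{1/2}\ell(\rho)Y$. We apply Poincar\'e's inequality on dyadic annuli, first to $|\nabla z|$ from the outside inward, and then to $z$ from $\rho=r$ outward. This yields $|z|_2\le C\rho\ell(\rho)Y$ in $B_{4\delta}$, with $C$ independent of $\delta$. Since $\varphi=\chi_0(\chi_0\varphi)+\chi_1(\chi_1\varphi)$, the estimate \eqref{phi} follows.

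To prove \eqref{b} we test \eqref{weak} with $\Ext(\chi\phi_j)$. By \eqref{ext} the bulk term is $O(M\lambda^{1/2})$. On $\Gamma$ we have $|v_j\cdot\nu|_1\le C\ee$, so by \eqref{slope} the right hand side is $-F'(\chi Z_jN)+O(r^{1/4}M)$. The strain of $\chi\phi_j$ on $\Gamma$ differs from $\chi$ times the strain of $\phi_j$ on $\CC'$ by $O(\ee/\rho+|\nabla\chi||v_j|)$. This is $O(r^{1/4})$ in $L_2$. As both $\D u$ and $\D\phi_j$ are trace-free, the pressures drop out up to the same error. Thus
\[\mu\int_\Gamma\chi\,T_j:\D u=-F'(\chi Z_jN)+O(r^{1/7}).\]
We apply Lemma \ref{recip} and insert $\hat w=a\cdot N+Z+Z_\omega+\psi+O(\ee|a|)$. By \eqref{gram}, the first three terms contribute $m_jb_j$. By \eqref{crude}, the cutoff causes an error $O((r/\lambda)^{1-\epsilon}r^{-1/2}M)=O(r^{1/7})$, and the last term is smaller still. By \eqref{growth}, the term $\psi$ contributes $O(rY)$. Lemma \ref{force} now gives \eqref{b}.

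By Lemma \ref{jacobi} (ii), $Q(\chi_0\varphi)\ge c\|\psi\|_\HH^2$. In \eqref{second} we write $\chi_0\varphi=Z+z$, and use \eqref{close} for $Z$ and (A2) for $z$. We obtain
\[F''(\chi_0\varphi N,\chi_0\varphi N)\ge c\|\psi\|_\HH^2-Cr^{-1-3\epsilon}|b|^2-C'\delta^{1/4}Y^2,\]
with $c$ and $C'$ independent of $\delta$. The principal part of $F''(\varphi N,\varphi N)$ is $\int(N\cdot\nu)^2(\Delta\varphi)^2$. Hence the difference of $F''(\varphi N,\varphi N)$ and the left hand side above equals $\int(N\cdot\nu)^2(\Delta(\chi_1\varphi))^2$ plus lower order terms supported outside $B_{2\delta}$. Their coefficients are controlled by the $L_4$-bound for $k$. By interpolation they are at most $\eta Y^2+C_\eta\|\varphi\|_{L_2}^2$ for any $\eta>0$, and $\|\varphi\|_{L_2}\le C(M+|a|)$. Choosing first $\delta$ and then $\eta$ small proves \eqref{coerc}.
\end{proof}

For the rest of this section we assume $|\alpha|\le2d$, so that $|b|\le C\B$. The next lemma shows that only a small fraction of a large dissipation can be located at the handle.

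\begin{lemma}\label{tang}
We have
\begin{equation}\label{K1}
|a|+|v|_1+|\varphi|_1\le Cr^{-5/12}M(1+y).
\end{equation}
For every $\eta>0$ there is $C_\eta$ such that, for sufficiently small $r$,
\begin{equation}\label{K2}
J:=\|(r/\rho)\nabla u\|_{L_2(\Omega)}+\Big(\sum_U(r/\rho)^2|v|_1^2\Big)^{1/2}\le\eta M+C_\eta\B.
\end{equation}
\end{lemma}
\begin{proof}
For $\rho\le4\lambda$, the estimates \eqref{close} and \eqref{phi} give
\[\rho|\D(\varphi N)|_0\le C(r/\rho+\ee)|\varphi|_1\le C\B,\qquad\text{hence}\qquad\rho|\D v|_0\le C(M+\B).\]
We pull $v$ back to $\CC'$, which changes $\rho|\D v|_0$ by at most $C\ee|v|_1$. We then cut it off near $\rho=2\lambda$ and apply Lemma \ref{jacobi} (iii). The cutoff contributes $(r/\lambda)^{3/4}|v|_0\le Cr^{1/2}|u-a|_0\le CM$. Therefore
\begin{equation}\label{vgrowth}
|v|_1\le C(\rho/r)^{3/4}(M+\B)
\end{equation}
for $\rho\le\lambda$. Evaluating $a=u-\varphi N-v$ on a cell with $\rho=r^{2/3}$ gives $|a|\le Cr^{-1/3}(M+\B)$. For $\rho\ge r^{2/3}$ the same bound then holds for $|v|_0+|\varphi|_0$. Interpolating with $|\varphi|_2\le Cr^{-1/2}(1+y)$ and using Korn's inequality on cells proves \eqref{K1} there. For $\rho\le r^{2/3}$, it follows from \eqref{phi} and \eqref{vgrowth}.

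Since $\sigma+2\epsilon<1/12$, the bound \eqref{K1} in turn implies \eqref{vgrowth} for $\rho\ge\lambda$. Hence $J\le C(M+\B)$, and the region $\rho\ge Rr$ contributes at most $CR^{-1/4}(M+\B)$ to $J$.

Suppose that \eqref{K2} fails. Then there is a sequence with $r\to0$, $\B/M\to0$ and $J\ge\eta M$. Rescale the handles to $\CC$. Then $\varphi/M\to0$ in $H^2_{loc}$, and a subsequence of $(v/M,T/M)$ converges weakly. Test \eqref{weak} with extensions of tangent fields. By \eqref{ext} the bulk term carries a factor $r^{1/2}$. So the limit solves the homogeneous problem in Lemma \ref{stokes}, and it vanishes. In particular, for each fixed $R$,
\begin{equation}\label{small}
|u-a|_0=o(M)\quad\text{for }\rho\le R^2r.
\end{equation}
Let $\beta$ be a cutoff with values in $[0,1]$ that equals $1$ for $\rho\le Rr$ and $0$ for $\rho\ge R^2r$, with $|\nabla\beta|\le C/(\rho\log R)$. Testing \eqref{weak} with $\beta(u-a)$ gives
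\begin{multline*}
2\mu_b\int_\Omega\beta|Du|^2+2\mu\int_\Gamma\beta|\D u|^2\\
\le|F'(\beta\varphi N)|+\int_\Gamma|T||\nabla\beta||u-a|+\int_\Omega|S||\nabla\beta||u-a|.
\end{multline*}
The first two terms are $o(M^2)$, by \eqref{slope} and \eqref{small}. By Poincar\'e's inequality on dyadic shells and \eqref{small}, the third is at most $CM^2/\log R+o(M^2)$. Since $R$ is arbitrary, the dissipation in each fixed region $\rho\le Rr$ is $o(M^2)$. By Korn's inequality and \eqref{small}, that region contributes $o(M)$ to $J$. Together with the bound for $\rho\ge Rr$, this contradicts $J\ge\eta M$.
\end{proof}

Now let $\Gamma_t$ be a smooth solution consisting of admissible surfaces. The condition $\Pi f=0$ determines $(p,O,r)$ locally and smoothly, by the implicit function theorem. Let $\xi$ be the velocity field of the moving similarity $p+rO$, and let $|\xi|$ be its maximum on $B_r(p)$. Differentiating the graph representation and the condition $\Pi f=0$ gives $\Pi\hat w=\xi\cdot N+O(r^{1-3\epsilon}|\xi|)$ at the scale of the handle. We compare this with the decomposition of $u$ and use \eqref{crude} and \eqref{phi}. This gives $|\xi|\le Cr^{-1/2}M$ and
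\begin{equation}\label{kin}
|\dot p-a|+|\dot r-b_1|+|r\dot\vartheta-b_2|+r|\dot O'|\le Cr^{1/2-5\epsilon}(1+y).
\end{equation}

We assume that a sufficiently high Sobolev norm of the curvature of $\Gamma_0$ is bounded by a fixed power of $1/r(0)$. By Proposition A in the appendix, the $H^3$-norms of $k$, $\varphi$ and $v$ are then bounded by a fixed power of $1/r$. For such quantities we shall use the inequality of Brezis and Gallouet \cite{BG} on a unit cell,
\begin{equation}\label{BG}
\|z\|_{L_\infty}\le C(1+\|z\|_{H^1})\log^{1/2}(2+\|z\|_{H^2}).
\end{equation}

\begin{proposition}\label{diss}
There is $c>0$ such that, for every $\eta>0$ and sufficiently small $r$,
\[r\frac{d}{dt}M^2+c\,y^2\le\eta M^2+C_\eta r^{-3\epsilon}.\]
\end{proposition}
\begin{proof}
By \eqref{weak} and the constraints, $(u,\varpi,q)$ is a critical point of
\[-2F'(u)-2\mu_b\int_\Omega|Du|^2-2\mu\int_\Gamma|\D u|^2+2\int_\Omega\varpi\Div u+2\int_\Gamma q\DIV u,\]
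and the critical value is $M^2-1$. To differentiate this value, we may transport $(u,\varpi,q)$ unchanged along any field $V$ that vanishes near $\pa\Omega$ and has $V\cdot\nu=w$. We take $V=a+\Ext(\varphi N)$, with $a$ cut off near $\pa\Omega$. Then
\[\frac{d}{dt}M^2\le-2F''(V,u)+C\int_\Omega|S||\nabla V||\nabla u|+C\int_\Gamma|T||\nabla V||\nabla u|,\]
where the gradients in the last integral are tangential. Differentiating the invariance of $F$ under translations and reparametrizations gives
\[F''(V,u)=F''(\varphi N,\varphi N)-dF(z),\qquad z=\nu\cdot\nabla_v(\varphi N).\]
Put $\Xi=\B/\rho+r^{-1/2-\epsilon}(1+y)$. We split $\varphi$ into $\chi_0Z$ and the remainder estimated in \eqref{phi}. Applying \eqref{BG} to the gradient of the remainder and to $v$, and using \eqref{K1} for $a$, we find
\[|\nabla V|\le C\Xi,\qquad|z|_1\le C\Xi(1+|v|_1).\]
With \eqref{stress} and \eqref{slope}, it follows that
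\begin{multline*}
\frac{d}{dt}M^2+2F''(\varphi N,\varphi N)\\
\le CM\|\Xi\nabla u\|_{L_2(\Omega)}+CM\Big(\sum_U\Xi^2(1+|v|_1+|\varphi|_1)^2\Big)^{1/2}.
\end{multline*}
Multiply by $r$. The first summand of $\Xi$ contributes at most $CM\B(J+\B)$. By \eqref{K1} and (A3), the second contributes at most $Cr^{1/12-6\epsilon}(1+y)^2$. The same bound holds for $r(M^2+|a|^2)$. So \eqref{coerc} and \eqref{K2} give
\[r\frac{d}{dt}M^2+2cy^2\le C\eta M^2\B+C_\eta r^{-3\epsilon}\B^2+Cr^\sigma(1+y)^2.\]
Finally, $\B=1+r^\sigma(1+y)$, $M^2\le r^{-4\epsilon}$ and $\sigma>4\epsilon$. Hence the terms containing $y$ on the right are absorbed for small $r$. Renaming $\eta$ gives the claim.
\end{proof}

\section{Collapse of the handle}\label{collapse}
We use the following local result, which is the main theorem of \cite{KL}. Let $\Gamma$ be smooth and not a round sphere, and let $s>4$. There is a time interval $(0,t_0)$ on which every sufficiently small height function in $W^{5-4/s}_s(\Gamma)$ starts a unique solution with height function in
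\[W^1_s(0,t_0;W^{2-1/s}_s)\cap L_s(0,t_0;W^{5-1/s}_s),\]
and this solution depends Lipschitz continuously on the datum.

The nonlinearities in \cite{KL} are analytic. So Angenent's parameter argument \cite{An}, applied to the flows of vector fields tangent to $\Gamma$, shows that smooth data give smooth solutions. Thus each smooth surface of positive genus starts a maximal smooth solution. Iterating the local result gives continuous dependence on compact time intervals.

\begin{theorem}\label{main}
Let $\mu_b,\mu,\kappa>0$ and $C_0\in\R$. Let $\Gamma^*\subset\Omega$ be a smooth closed surface of genus $\mathsf g$, and let $x^*\in\Gamma^*$ be a point with principal curvatures $k_1\ne k_2$. Put $\gamma=4\pi/m_1$, with $m_1$ from Lemma \ref{stokes}. For every sufficiently small $r_0>0$ there is a smooth embedded surface $\Gamma_0$ of genus $\mathsf g+1$, equal to $\Gamma^*$ outside the ball of radius $3r_0^{1/3}$ about $x^*$, for which the solution of \eqref{sys} has a finite maximal existence time $t_*$. Moreover:
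\begin{itemize}
\item[(i)] There are $r(t)\to0$, $p(t)\to p_*$ and a rotation $O_*$ such that, as $t\to t_*$,
\[\frac{\Gamma_t-p(t)}{r(t)}\to O_*\CC\quad\text{in }C^2_{loc},\qquad r(t)\max_{\Gamma_t}|k|\to\max_\CC|k|.\]
\item[(ii)] We have $r(t)/(t_*-t)\to\gamma\kappa d_*/\mu$ for some $d_*>0$. As $r_0\to0$,
\[d_*\to|k_1-k_2|,\qquad r_0/t_*\to\gamma\kappa|k_1-k_2|/\mu.\]
\item[(iii)] Away from $p_*$, the surfaces $\Gamma_t$ converge in $C^1$ and in $H^2$ to a closed embedded surface $\Gamma_{t_*}\subset\Omega$ of class $W^2_4$ and genus $\mathsf g$, and
\[F(\Gamma_t)\to F(\Gamma_{t_*})+\kappa(4\pi^2-8\pi).\]
\item[(iv)] $\Gamma_0$ lies on a compact path of smooth surfaces with the following property. Every continuous path sufficiently close to it in $C^\infty$ contains an initial surface whose evolution satisfies (i)--(iii).
\end{itemize}
\end{theorem}

The initial surfaces have to be prepared so that their dissipation is bounded.

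\begin{lemma}\label{data}
For small $r$ there is a continuous family of admissible surfaces with $p=0$ and $O=R_\vartheta$, $|\vartheta|\le\pi/8$, which equal $\Gamma^*$ outside $B_{3\lambda}$ and satisfy
\[|f|_m\le C_m\rho^2\ \text{ for all }m,\qquad\alpha=d+O(r^{1/3}),\qquad M\le C.\]
The constants $C_m$ do not depend on $\delta$.
\end{lemma}
\begin{proof}
On $\CC$, let $f_0$ be the quadratic form $\frac12k(0)(R_\vartheta x',R_\vartheta x')$, multiplied by a radial cutoff that vanishes in $B_{10}$ and equals $1$ near infinity. Then $Lf_0=O(\rho^{-4})$. Consider
\[z=-Lf_0-2C_0K+c_1T_1:k+c_2T_2:k=O(\rho^{\epsilon-4}).\]
By \eqref{growth}, $z$ defines a bounded functional on $\HH$. It annihilates tilts and horizontal translations by the half-turn symmetry. It also annihilates the vertical translation $\nu_3$. Indeed, we have \eqref{gram}, the integral $\int K\nu_3$ is a multiple of $\int_{S^2}\nu_3=0$, and the boundary terms of $\int_{B_R}\nu_3Lf_0$ are $O(R^{-2})$. By \eqref{gram} we can choose $c_1,c_2$ so that $z$ annihilates $Z_1$ and $Z_2$.

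Lemma \ref{jacobi} (ii) now gives $f_1\in\HH$ with $Lf_1=z$ and $\Pi f_1=0$. By \eqref{growth} and interior estimates, $|f_1|_m\le C_m\rho^{1+\epsilon}$. We take the normal graph of $f=r^2(f_0+f_1)$ over $\CC'=rR_\vartheta\CC$. Where $|x'|$ is comparable to $\lambda$, its height differs from that of $\Gamma^*$ by $O(\lambda^3)$ in all norms $|\cdot|_m$. We interpolate between the two heights on $\lambda\le|x'|\le2\lambda$. This gives (A1), (A2), and the claims about $f$ and $\alpha$.

The remainder in \eqref{first} is now $O(\rho^{-1})$ pointwise. In the gluing region both the elastic force and $T_j:k'$ are $O(\lambda^{-1})$. Since $\rho^{-1}$ is bounded in $L_{4/3}$,
\[dF(w)=\sum_jc_j\int_{\CC'}\chi(T_j:k')\hat w+O(\|w\|_{L_4(\Gamma)}).\]
By Lemma \ref{recip} and \eqref{stress}, neither of which uses (A3), the right hand side is $O(M)$. Thus $M^2-1=-dF(w)\le CM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
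We start from the surfaces of Lemma \ref{data} with $r=r_0$ and angle $\vartheta_0$. Below, $o(1)$ refers to $r_0\to0$. We introduce a slow time and an angle by
\[\tau=\int_0^t\frac{dt'}{r},\qquad\Theta=2\vartheta-\arg\alpha.\]
Let $\mathcal I$ be the maximal time interval on which the solution exists, is admissible, and satisfies
\begin{equation}\label{boot}
r\le2r_0,\qquad|\alpha-d|\le d/2,\qquad\int_0^\tau\E\,d\tau'\le r_0^{\sigma/2},\qquad|\Theta|\le\pi/3.
\end{equation}

\emph{Step 1: equations of motion.} The height function $h$ in the definition of $\alpha$ satisfies $|\pa_th|\le C(|\varphi|+|\dot p-a|+\lambda|\dot O'|)$. We move the derivatives in $\alpha$ onto $\zeta$ and use \eqref{phi}, \eqref{kin} and Lemma \ref{force}. This gives
\[r|\dot\alpha|\le Cr\lambda^{-2}\big(\B+\lambda r^{-1/2-5\epsilon}(1+y)\big)+Cr^{1/13}|\dot r|\le C\E.\]
Together with \eqref{b} and \eqref{kin}, we obtain on $\mathcal I$
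\begin{equation}\label{ode}
\begin{gathered}
\pa_\tau\log r=-\frac{4\pi|\alpha|}{\mu m_1}\cos\Theta+O(\E),\qquad\pa_\tau\Theta=\frac{16\pi|\alpha|}{\mu m_2}\sin\Theta+O(\E),\\
|\pa_\tau\alpha|+|\pa_\tau p|+|\pa_\tau O'|\le C\E.
\end{gathered}
\end{equation}
Hence $|\alpha-d|+|p|+|Oe_3-e_3|=o(1)$, and there is $c_0>0$ such that
\begin{equation}\label{decay}
\tfrac12e^{-C(\tau'-\tau)}\le r(\tau')/r(\tau)\le\tfrac32e^{-c_0(\tau'-\tau)}\qquad\text{for }\tau\le\tau'.
\end{equation}

\emph{Step 2: the dissipation.} We apply Proposition \ref{diss} with $\eta=c_0\epsilon$. Gronwall's lemma, \eqref{decay} and $M(0)\le C$ give
\[M^2(\tau)\le Ce^{\eta\tau}+C\int_0^\tau e^{\eta(\tau-s)}r(s)^{-3\epsilon}\,ds\le Cr(\tau)^{-3\epsilon}.\]
This improves (A3). Integrating the same differential inequality over an interval of length at most one gives $\int y^2\,d\tau\le Cr^{-3\epsilon}$ there. Summing with \eqref{decay} yields $\int\E\,d\tau\le Cr_0^{\sigma-2\epsilon}$. So the first three conditions in \eqref{boot} are improved as well.

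\emph{Step 3: the shape.} Let $\mathcal K=\int_{\Gamma_t}\beta(|x-p|/\lambda)|k|^4$, where $\beta$ increases from $0$ to $1$ on $[1/2,1]$. We differentiate along $a+\varphi N$. On cells meeting the support, Lemma \ref{basic} gives $\|k\|_{L_6(U)}^3\le Cr^{-9\epsilon}\rho$. The time derivative of $k$ has $L_2(U)$-norm at most $C\rho^{-1}|\varphi|_2$. The motion of the cutoff affects only cells on which $\int|k|^4\le r^{1/2}$. Hence
\[|\pa_\tau\mathcal K|\le Cr^{1/2-10\epsilon}(1+y)\le C\E,\]
and so $\mathcal K\le\|k\|^4_{L_4(\Gamma^*)}+o(1)$. This improves the curvature bound in (A2). Next, $\|f^*\|_{L_2}\le C\int M\,dt=o(1)$, so $\|f^*\|_{C^1}=o(1)$ by interpolation with $W^2_4$.

For $\rho\le4\lambda$, the estimate \eqref{close} gives $|f|_*\le\rho^{3/2}$. For $\rho\ge2\lambda$ we have $|\nabla^2f|\le C(|k|+r\rho^{-2})$, which is bounded in $L_4$. Morrey's inequality on successive dyadic annuli gives $|f|_*\le C'\rho^{3/2}$ on the whole inner chart, with $C'$ independent of $\delta$. For small $\delta$ this improves the remaining bound in (A2).

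If $\tau$ is bounded on $\mathcal I$, then $r$ is bounded below by \eqref{decay}. Proposition A then gives a smooth surface at the end of $\mathcal I$, from which the solution continues. Therefore either $|\Theta|$ reaches $\pi/3$, or $\tau$ runs through all of $[0,\infty)$.

\emph{Step 4: shooting.} Let $\mathcal S_\pm$ be the set of those $\vartheta_0$ for which $\pm\Theta>\pi/6$ at some time in $\mathcal I$. These sets are open, by continuous dependence and Step 3. They contain $\pm\pi/8$, respectively. They are disjoint, because by \eqref{ode} the quantity $|\Theta|$ can decrease only by $o(1)$. Hence some $\vartheta_0$ belongs to neither set. For this value, $\tau\to\infty$ and $r\to0$, and $t_*:=\int_0^\infty r\,d\tau$ is finite.

\emph{Step 5: asymptotics.} Along this solution $|\Theta(\tau)|\le C\int_\tau^\infty\E$. Otherwise, by \eqref{ode}, $\Theta$ would stay away from zero and would eventually leave $[-\pi/6,\pi/6]$. So $\Theta\to0$, and $\alpha$, $p$ and $O$ converge. Put $d_*=\lim|\alpha|=d+o(1)$. By \eqref{ode}, \eqref{decay} and dominated convergence,
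\[\frac{t_*-t}{r}=\int_0^\infty\frac{r(\tau+s)}{r(\tau)}\,ds\to\frac{\mu m_1}{4\pi d_*}\qquad(\tau\to\infty).\]
The same argument at $\tau=0$, with $r_0\to0$, completes (ii).

By Lemma \ref{basic} and \eqref{BG}, we have $|\nabla^2f|\le Cr^{-4\epsilon}$ in $B_{3\delta}$ and $|k|\le Cr^{-4\epsilon}$ outside. This gives (i). In particular, $t_*$ is the maximal existence time.

Away from $p_*$, the surfaces are locally graphs of functions $h$ over fixed planes, bounded in $W^2_4$. We have $\pa_th=(a+\varphi N)\cdot(-\nabla h,1)$, and hence
\[r\|\pa_th\|_{H^2}\le CMr^{1/2}(1+y)\le C\E.\]
So $h$ converges in $H^2$ and in $C^1$. By Step 3, the limit near $p_*$ is a graph over a punctured disc, with gradient $O(\rho^{1/2})$ and second derivatives in $L_4$. The puncture is removable in $W^2_4$. The resulting closed surface is a $C^1$-small graph over $\Gamma^*$, so it is embedded and has genus $\mathsf g$. By (A2), the energy of $\Gamma_t$ in $\{\rho\le s\}$ converges to $W(\CC)$ if first $t\to t_*$ and then $s\to0$. This proves (iii).

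Finally, the argument used the initial surfaces only through estimates on finitely many derivatives, and through $\pm\Theta(0)>\pi/6$ at the two ends of the path. These properties survive small perturbations of the path, which proves (iv).
\end{proof}

\begin{corollary}
Let $\Gamma^*\subset\Omega$ be a smooth closed surface of genus $\mathsf g$ that is not a round sphere, and let $\eta>0$. There is a smooth vesicle of genus $\mathsf g+1$, with the area and enclosed volume of $\Gamma^*$ and energy less than $F(\Gamma^*)+\kappa(4\pi^2-8\pi)+\eta$, which loses a handle in finite time. For $C_0=0$, there are tori with energy less than $4\pi^2\kappa+\eta$ which do so.
\end{corollary}
\begin{proof}
As $r_0\to0$, the surfaces of Lemma \ref{data} have energy $F(\Gamma^*)+\kappa W(\CC)+o(1)$, and their area and volume tend to those of $\Gamma^*$. The functions $1$ and $H$ are independent on $\Gamma^*\setminus B_{6\delta}$. So both quantities can be restored by a smooth perturbation of size $o(1)$ that is supported there and depends continuously on $\vartheta_0$. The proof above is unaffected. For the last claim we take for $\Gamma^*$ a nearly round ellipsoid, whose energy is close to $8\pi\kappa$.
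\end{proof}

\appendix
\section*{Appendix. Higher regularity}
\begin{propA}
Let $\Gamma_t$, $0\le t\le t_1$, be a smooth solution consisting of admissible surfaces, and let $r=r(t_1)$. If $t_1\ge r^2$, then every Sobolev norm of $k$ and of $u$ on $\Gamma_{t_1}$ is bounded by a power of $1/r$. If $t_1<r^2$, the bound is polynomial in $1/r$ and in a higher Sobolev norm of the curvature of $\Gamma_0$.
\end{propA}
\begin{proof}
Fix a large integer $m$. Let $\Lambda$ denote quantities bounded by a power of $1/r$, and write $\|\cdot\|_s$ for the norm of $H^s$. Let $\Gamma^\circ$ be obtained by gluing $\CC'(t_1)$ to $\Gamma^*$ in $B_{3\delta}\setminus B_{2\delta}$. Since $|\xi|\le Cr^{-1/2}M$, for $t\ge t_1-r^2$ we can write $\Gamma_t=\{x+h\rho\nu^\circ\}$ as a $C^1$-small graph over $\Gamma^\circ$. By Lemma \ref{basic}, $\|h\|_3\le\Lambda$.

The Euler-Lagrange operator of $F$ in the variable $h$ has the form
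\[\G=\mathcal Ah+\Div c_1+c_0,\qquad\mathcal A=\nabla^2\cdot(\mathsf a\nabla^2).\]
Here $\mathsf a(x,h,\nabla h)$ is a positive multiple of $g^{-1}\otimes g^{-1}$, with $g$ the metric of $\Gamma_t$, and $c_0,c_1$ are at most quadratic in $\nabla^2h$. By \eqref{weak} and \eqref{stress}, $\|\G\|_{-1/2}\le\Lambda$. Products of two $H^1$-functions lie in $H^{1/2}$, so elliptic regularity gives $\|h\|_{7/2}\le\Lambda$. In particular $\nabla^2h$ is bounded by $\Lambda$.

We map $\Gamma^\circ$ to $\Gamma_t$ by a shift along $\rho\nu^\circ$, cut off in a collar. We also multiply the velocity by a matrix depending on $(h,\nabla h)$, chosen so that tangent fields correspond to tangent fields and the transversal component of the new velocity $\tilde u$ is $\tilde w=\pa_th$. The unknown $\mathsf U=(\tilde u,\varpi,q)$ lies in the fixed space
\[\{\tilde u\in H^1_0(\Omega):P\tilde u\in H^1(\Gamma^\circ)\}\times L_2(\Omega)\times L_2(\Gamma^\circ),\]
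and $\|\mathsf U\|\le\Lambda$. The weak form, including the constraints, becomes
\[\mathfrak s(\mathsf U,\mathsf U')=-\int\G\tilde w'.\]
The coefficients $c$ of the symmetric form $\mathfrak s$ are smooth in $(x,h,\nabla h)$ and polynomial in $\nabla^2h$.

Take finitely many vector fields $X$ spanning $T\Gamma^\circ$. Extend them to the collar as products, and cut them off in the region where $c$ does not depend on $h$. Put
\[\NN=1+\|h\|_{m+7/2}+\sum_X\|X^m\mathsf U\|.\]
Differentiating the weak form gives
\begin{equation}\label{diff}
\mathfrak s(X^m\mathsf U,\mathsf U')=-\int(X^m\G)\tilde w'+\langle R,\mathsf U'\rangle.
\end{equation}
Apart from lower derivatives of $\G$, the remainder $R$ consists of products of $X^jc$ with the $L_2$-components of $X^i\mathsf U$, where $i+j\le m$ and $i<m$. For $j\ge1$ we use $H^{1/2}\subset L_4$ on each parallel surface. Interpolation bounds the two factors by $\Lambda\NN^{(j-1)/m}$ and $\Lambda\NN^{(i+1/2)/m}$. The other terms are at most $\Lambda\NN^{1-1/m}$. Hence $\|R\|\le\Lambda\NN^{1-1/(2m)}$. Similarly, the tame product estimates give
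\[\|X^m\G-\mathcal AX^mh\|_{-1/2}\le\Lambda(1+\|h\|_{m+5/2})\le\Lambda\NN^{1-1/m}.\]

The test fields from Lemma \ref{basic}, used in \eqref{diff}, bound $X^m\varpi$ and $X^mq$ by $\Lambda(\|X^m\tilde u\|+\|R\|)$, up to their means. These means are of lower order, by an integration by parts. Arbitrary test fields then bound $\|X^m\G\|_{-1/2}$, and hence $\|h\|_{m+7/2}$. Thus $\NN\le\Lambda(1+\sum_X\|X^m\tilde u\|)$. Testing \eqref{diff} with $X^m(\tilde u,-\varpi,-q)$ and using Korn's inequality in the bulk and on the surface, we arrive at
\begin{equation}\label{top}
\Lambda^{-1}\NN^2\le\Lambda-\sum_X\int(\mathcal AX^mh)\,X^m\pa_th.
\end{equation}

Let $E_m=\frac12\sum_X\int\mathsf a(\nabla^2X^mh,\nabla^2X^mh)$. The sum in \eqref{top} equals $\dot E_m$ up to an error of at most
\[\Lambda\|\pa_th\|_{5/2}\|h\|_{m+2}^2\le\Lambda\NN^{2-1/m}.\]
Also $E_m\le\Lambda\NN^{2-3/m}$. Therefore
\[\dot E_m+\Lambda^{-1}E_m^{1+1/m}\le\Lambda.\]
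This gives $E_m(t_1)\le\Lambda$ if $t_1\ge r^2$, and $E_m(t_1)\le E_m(0)+\Lambda$ otherwise. By ellipticity, $\|h\|_{m+2}^2\le\Lambda(1+E_m)$. Since $m$ is arbitrary, the bounds for $k$ follow, and \eqref{top} then gives those for $u$.
\end{proof}

\end{document}
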